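\documentclass{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{main}{Main Theorem}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\IC}{\mathbb{C}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\NS}{\mathrm{NS}}
\newcommand{\XBH}{X_{\mathrm{BH}}}

\title[K3 surfaces with many rational curves of small area]{K3 surfaces with the maximal number of rational curves of small area}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Miyaoka bounded the number of rational curves of degree at most $d$ on a K3 surface of degree greater than $4d^2$. Below this range, sharp bounds have been published for lines, and for conics on quartics and sextics. In this paper we prove that a complex K3 surface with a K\"ahler class of volume $1$ contains at most $176$ rational curves of area at most $1$. Equality holds in exactly one case: the intersection of three quadrics with an action of the Mathieu group $M_{20}$ whose equations were found by Bonnaf\'e and Sarti. In particular, for every $d$, a K3 surface of degree at least $2d^2$ contains at most $176$ rational curves of degree at most $d$, and this is sharp for every even $d$. We also give an exact formula for the number of conics on a smooth intersection of three quadrics in $\IP^5$, and we show that every other smooth octic K3 surface has at most $160$ conics. The value $176$ for conics on octics was announced by Degtyarev. The proofs use no computer.
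\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complex K3 surface, projective or not, and let $\kappa$ be a K\"ahler class on $X$. The \emph{volume} of $X$ is $\kappa^2/2$ and the \emph{area} of a curve $C$ is $\kappa\cdot C$. How many rational curves can have small area, compared with the volume? For a hyperplane class this is the classical problem of counting curves of low degree on a projective surface. It goes back to Segre's theorem that a smooth quartic has at most $64$ lines \cite{Se,RS1}.

Let $h$ be a polarization with $h^2=2n$, and let $r_i$ be the number of rational curves of degree $i$. Miyaoka \cite{Mi} proved that
\[
\frac1d\,r_1+\frac2d\,r_2+\dots+r_d\le \frac{24\,n}{n-2d^2}\qquad\text{if } n>2d^2 .
\]
The case $n\gg d^2$ is now well understood \cite{RS2,DR1}. Outside Miyaoka's range the known sharp results concern one value of $d$ at a time. The maximal number of lines is known in every degree \cite{D1,D2}. By computations in Niemeier lattices, Degtyarev showed that the maximal number of conics is $285$ on a sextic \cite{D3} and $800$ on a quartic \cite{D5}.

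The last two records are attained by surfaces with an action of one of Mukai's maximal symplectic groups \cite{Mu}. In particular, the quartic with $800$ conics is one of the three K3 surfaces acted on by a finite group strictly containing $M_{20}$, classified in \cite{BS,BH}. Another of the three is the surface $\XBH\subset\IP^5$, for which Bonnaf\'e and Sarti \cite[\S5]{BS} found the equations
\begin{equation}\label{eq:BH}
\begin{cases}
x_1^2+x_4^2-\phi x_5^2+\phi x_6^2=0,\\
x_2^2-\phi x_4^2+x_5^2-\phi x_6^2=0,\\
x_3^2+\phi x_4^2-\phi x_5^2+x_6^2=0,
\end{cases}
\qquad \phi=\frac{1+\sqrt5}{2},
\end{equation}
together with two orbits of $80$ and $96$ conics. We show that $\XBH$ is extremal among all K\"ahler K3 surfaces, with no assumption on the group, the polarization or the degrees of the curves.

\begin{main}
A K3 surface $X$ with a K\"ahler class $\kappa$ of volume $1$ contains at most $176$ rational curves of area at most $1$. Equality holds if and only if there is an isomorphism $X\cong\XBH$ under which $2\kappa$ is the hyperplane class.
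\end{main}

This is Theorem~\ref{thm:main}. It gives $r_1+\dots+r_d\le176$ for all $n\ge d^2$, which is sharp for every even $d$ (Corollary~\ref{cor:degree}). The proof has two halves. In Theorem~\ref{thm:reduction} we show that the presence of $176$ such curves forces $2\kappa$ to be integral and very ample, so that $X$ is an octic in $\IP^5$. In Theorem~\ref{thm:octic} we show that a smooth octic has at most $160$ conics unless it is $\XBH$.

The second half is close to work of Degtyarev. In \cite{D4} he proved that $\XBH$ is the unique maximizer among the octics containing $16$ disjoint smooth conics, and he found an octic with $160$ conics. In \cite[\S1.1]{D5} he announced a forthcoming proof that $176$ is the maximal number of conics on all smooth octics. To our knowledge that proof has not appeared. We claim no priority for this value, and we do not use the announcement.

Some of our tools are known. Lemma~\ref{lem:key}(a) is the relative bound for spherical codes \cite{DGS}, which has been applied to lines on surfaces following Elkies (see \cite[\S2.3]{DR2}). Part (b) is a Lorentzian version of it that allows curves of unequal area. The link between conics on an intersection of three quadrics and tritangents of its discriminant appears in \cite[Proposition~3.8]{IK}; we turn it into an exact count. The hexagons with ten Brianchon points in Lemma~\ref{lem:hexagon} were studied by Dye \cite{Dy}, and we include the short proof of what we need.

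\medskip

\noindent{\sc Notation -} A \emph{rational curve} is irreducible and reduced, and may be singular. A \emph{root} is a class of square $-2$ in the N\'eron--Severi group $\NS(X)$, and an \emph{isotropic class} is a non-zero class of square $0$ in $\NS(X)$. We identify a curve, or an elliptic pencil, with its class. We always normalize $\kappa^2=2$. For $x\in H^{1,1}(X,\IR)$ we denote by $\bar x$ its projection to $\kappa^\perp$. This is a Euclidean space of dimension $19$ for the product
\[
\langle\bar x,\bar y\rangle=\tfrac12(\kappa\cdot x)(\kappa\cdot y)-x\cdot y .
\]
In particular $x^2\le(\kappa\cdot x)^2/2$, with equality only if $x\in\IR\kappa$. We use the following standard facts \cite{Hu,SD}.
\begin{itemize}
\item[(K1)] No root is orthogonal to $\kappa$. A root of positive area is effective.
\item[(K2)] An irreducible curve of square $0$ is a fibre of an elliptic pencil, and so is the sum of two smooth rational curves with intersection number $2$. Distinct elliptic pencils satisfy $E\cdot E'\ge2$. The Euler numbers of the singular fibres of a pencil add up to $24$, so these fibres have at most $24$ components in total.
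\item[(K3)] If $X$ is projective, a nef isotropic class is a multiple of an elliptic pencil. An isotropic class of positive area can be made nef by reflections in smooth rational curves, each of which lowers the area.
\item[(K4)] An ample class $L$ with $L^2=8$ is very ample if and only if $L\notin2\NS(X)$ and no elliptic pencil has degree at most $2$. In this case $X\subset\IP^5$ is a complete intersection of three quadrics if and only if no elliptic pencil has degree $3$.
\end{itemize}

\section{K3 surfaces with many rational curves of small area}\label{sec:reduction}

In this section we establish the basic inequalities, and we prove that a K3 surface with $176$ rational curves of area at most $1$ is an octic.

A finite set of non-zero vectors in a Euclidean space is \emph{obtuse} if the product of any two distinct members is at most $0$. We make it a graph by joining the non-orthogonal pairs. Its connected components span mutually orthogonal subspaces. The next lemma is classical.

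\begin{lemma}\label{lem:obtuse}
A component of an obtuse set is either linearly independent, or satisfies a unique linear relation up to scalars, whose coefficients may be taken all positive. Hence an obtuse set in $\IR^n$ with $A$ dependent components has at most $n+A\le2n$ elements.
\end{lemma}

\begin{proof}
Given a relation $\sum m_vv=0$ in a component, put $u=\sum_{m_v>0}m_vv=\sum_{m_v<0}|m_v|v$. Then $\langle u,u\rangle\le0$, so $u=0$. Pairing $u$ with the vectors for which $m_v\le0$ shows that $\{v\mid m_v>0\}$ is empty or the whole component. The same holds for $\{v\mid m_v<0\}$. So the coefficients of a non-zero relation are all non-zero and of the same sign, and the space of relations has dimension at most $1$.
\end{proof}

For a finite set $\CC$ of roots we put
\[
\Phi(\CC)=\sum_{c\ne c'}(c\cdot c')(c\cdot c'-1),
\]
the sum being over ordered pairs in $\CC$.

\begin{lemma}\label{lem:key}
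Let $\CC$ be a set of $N$ roots.
\begin{enumerate}
\item[(a)] If they all have area $1$, then $\Phi(\CC)\ge\frac{3}{38}N^2-6N$.
\item[(b)] Suppose that their span contains a class of positive square. Then there is $e\in H^{1,1}(X,\IR)$, with $e^2=1$ and $\kappa\cdot e>0$, such that
\[
\Phi(\CC)\ge N^2\Bigl(\frac1{16}+\frac{20}{19}\bigl(\tau-\tfrac38\bigr)^2+\sigma^2\Bigr)-6N .
\]
Here $\mu$ and $\sigma\ge0$ are the mean and the standard deviation of the numbers $c\cdot e$ for $c\in\CC$, and $\tau=\mu^2+\sigma^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
If we include the diagonal pairs, the sum defining $\Phi(\CC)$ becomes $\Phi(\CC)+6N$.

(a) We have $(c\cdot c')(c\cdot c'-1)=\langle\bar c,\bar c'\rangle^2-\frac14$. The Gram matrix of the $\bar c$ has trace $5N/2$ and rank at most $19$. So the sum of the squares of its entries is at least $25N^2/76$, and $\frac{25}{76}-\frac14=\frac3{38}$.

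(b) The real span $U$ of $\CC$ has signature $(1,r)$ with $r\le19$, and the form $x\mapsto\sum_c(c\cdot x)^2$ is positive definite on $U$. So $U$ has a basis $e,e_1,\dots,e_r$ which is orthogonal both for this form and for the intersection form, with $e^2=1$, $e_i^2=-1$ and $\kappa\cdot e>0$. Put $\lambda_i=\sum_c(c\cdot e_i)^2$. From
\[
c\cdot c'=(c\cdot e)(c'\cdot e)-\sum_i(c\cdot e_i)(c'\cdot e_i)
\]
we get $\sum\lambda_i=N(2+\tau)$ and
\[
\sum_{c,c'}(c\cdot c')^2=N^2\tau^2+\sum_i\lambda_i^2\ge N^2\Bigl(\tau^2+\frac{(2+\tau)^2}{19}\Bigr),\qquad
\sum_{c,c'}c\cdot c'\le N^2\mu^2=N^2(\tau-\sigma^2).
\]
Subtract, and use $\tau^2-\tau+\frac1{19}(2+\tau)^2=\frac1{16}+\frac{20}{19}(\tau-\frac38)^2$.
\end{proof}

\begin{remark}\label{rem:span}
The hypothesis of (b) holds for any set of more than $38$ smooth rational curves. Otherwise their span is negative semi-definite. Modulo the radical, and after changing the sign of the form, they then give an obtuse set in dimension at most $19$, contradicting Lemma~\ref{lem:obtuse}.
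\end{remark}

A singular rational curve $C$ of area at most $1$ satisfies $0\le C^2\le\frac12$. So it is a fibre of an elliptic pencil of area at most $1$. Such pencils are easily dealt with.

\begin{lemma}\label{lem:pencil}
If $X$ has an elliptic pencil $F$ of area at most $1$, then $X$ contains at most $61$ rational curves of area at most $1$.
\end{lemma}

\begin{proof}
There is no other such pencil $F'$, since we would have $4\le(F+F')^2\le2$. At most $24$ of the curves lie in fibres of $F$, and the others are therefore smooth, with $c\cdot F\ge1$. For distinct curves $c,c'$ among these we have
\[
\langle\bar c,\bar F\rangle\le-\tfrac12,\qquad 0<\langle\bar F,\bar F\rangle\le\tfrac12,\qquad\langle\bar c,\bar c'\rangle\le\tfrac12 .
\]
So the projections of $\bar c$ and $\bar c'$ to $\bar F^\perp$ have product at most $\frac12-\frac12=0$. They do not both vanish, for then $\bar c$ and $\bar c'$ would be negative multiples of $\bar F$ and $\langle\bar c,\bar c'\rangle\ge2$. By Lemma~\ref{lem:obtuse} there are at most $2\cdot18+1$ such curves.
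\end{proof}

The main result of this section is the following.

\begin{theorem}\label{thm:reduction}
Suppose that $X$ contains at least $176$ rational curves of area at most $1$. Then $2\kappa$ is the class of a very ample divisor, which embeds $X$ in $\IP^5$ as a smooth octic.
\end{theorem}

\begin{proof}
Fix a set $\CC$ of exactly $N=176$ of these curves. By Lemma~\ref{lem:pencil}, no elliptic pencil has area at most $1$, and all members of $\CC$ are smooth. We will use twice the following observation:
\begin{equation}\label{eq:noB}
\text{\it if $\kappa\in\NS(X)$, then no isotropic class $E$ has area $2$.}
\end{equation}
Indeed, $\kappa-E$ would be a root orthogonal to $\kappa$.

\medskip
\noindent{\bf Step 1: $c\cdot c'\le2$ for all $c,c'\in\CC$.}
If $c\cdot c'\ge3$, then $(c+c')^2\ge2$ and $c+c'$ has area at most $2$, so $c+c'=\kappa$. Then $\kappa$ is integral and every member of $\CC$ has area $1$. By \eqref{eq:noB} no two members have product $2$, and each member $c$ has product $3$ with at most one other, namely $\kappa-c$. Thus $\Phi(\CC)\le6N$, and Lemma~\ref{lem:key}(a) gives $N\le152$, a contradiction.

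\medskip
Let $\delta(c)$ be the number of $c'\in\CC$ with $c\cdot c'=2$, and put $D=\sum_c\delta(c)$, so that $\Phi(\CC)=2D$. Let $\EE$ be the set of elliptic pencils $c+c'$ given by these pairs. For $E\in\EE$, let $y_E$ be the number of ordered pairs with sum $E$. Then $\sum y_E=D$, and $y_E\le24$ by (K2).

\medskip
\noindent{\bf Step 2: $\delta(c)\le5$ for all $c\in\CC$.}
Suppose that $\delta=\delta(c)\ge2$, and let $E_i=c+c'_i$, for $1\le i\le\delta$, be the corresponding pencils. They are distinct and orthogonal to $c$. The class
\[
x=\sum E_i-2c=\sum c'_i+(\delta-2)c
\]
has positive area at most $2\delta-2$, and $x^2\ge2\delta(\delta-1)-8$. Hence $2\delta(\delta-1)-8\le2(\delta-1)^2$, that is, $\delta\le5$.

\medskip
\noindent{\bf Step 3: $D>480$.}
Suppose that $D\le480$, and take $e,\mu,\sigma,\tau$ from Lemma~\ref{lem:key}(b), which applies by Remark~\ref{rem:span}. Since $N^2/16-6N=880$, we obtain
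\begin{equation}\label{eq:slack}
D\ge440,\qquad\bigl(\tau-\tfrac38\bigr)^2+\sigma^2\le\frac{80}{176^2}.
\end{equation}
We estimate the weighted mean $m=\frac1D\sum_c\delta(c)\,(c\cdot e)$ in two ways.

First, the class $z=\sum y_EE=2\sum\delta(c)c$ lies in the positive cone, so $z\cdot e>0$, and
\[
(2Dm)^2=(z\cdot e)^2\ge z^2\ge2\Bigl(D^2-\sum y_E^2\Bigr)\ge2D(D-24).
\]
Thus $m\ge\sqrt{(D-24)/(2D)}\ge\sqrt{416/880}>0.68$.

Secondly, the Cauchy--Schwarz inequality and Step~2 give
\[
m-\mu=\sum_c\Bigl(\frac{\delta(c)}D-\frac1N\Bigr)(c\cdot e-\mu)
\le\sigma\sqrt{\frac{N\sum\delta(c)^2}{D^2}-1}\le\sigma\sqrt{\frac{5N}D-1}\le\sigma .
\]
By concavity, $\mu\le\sqrt\tau\le\sqrt{3/8}+\sqrt{2/3}\,(\tau-\frac38)$. Using Cauchy--Schwarz again, and \eqref{eq:slack}, we get
\[
m\le\mu+\sigma\le\sqrt{\frac38}+\sqrt{\frac53}\cdot\frac{\sqrt{80}}{176}<0.679 .
\]
This is a contradiction.

\medskip
\noindent{\bf Step 4: two pencils in $\EE$ have sum $2\kappa$.}
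The pencils in $\EE$ have area at most $2$, and $E\cdot E'\ge2$ for $E\ne E'$. So the vectors $\bar E$ form an obtuse set, and $\langle\bar E,\bar E'\rangle=0$ forces both pencils to have area $2$. By Step~3 we have $|\EE|\ge21$, so this set is disconnected by Lemma~\ref{lem:obtuse}. Therefore every $E\in\EE$ has area $2$. In particular $E=\kappa+\bar E$ and $\langle\bar E,\bar E\rangle=2$, and every curve with $\delta(c)>0$ has area $1$.

Suppose that no two of the $\bar E$ are opposite. Then each dependent component spans a space of dimension at least $2$. The number $A$ of these components satisfies $A\le9$ and $|\EE|\le19+A$.

Let $24-s$ be the number of curves in $\CC$ of area less than $1$, and let $c$ be one of them. A dependent component gives a relation $\sum m_EE=(\sum m_E)\kappa$ with all $m_E>0$. Intersecting it with $c$ shows that $c\cdot E=0$ for some $E$ in the component. So $c$ is a component of a singular fibre of $E$, and it is not one of the $y_E$ components already counted. By (K2),
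\[
D\le24(19+A)-A(24-s)=456+As .
\]
Step~3 now gives $s>0$, whence $D\le456+9s$. On the other hand, Lemma~\ref{lem:key}(a), applied to the $152+s$ curves of area $1$ in $\CC$, gives
\[
D\ge\tfrac3{76}(152+s)^2-3(152+s)=456+9s+\tfrac3{76}s^2 .
\]
This is a contradiction. Hence $\bar E'=-\bar E$ for some $E,E'\in\EE$, that is, $E+E'=2\kappa$.

\medskip
The class $L=2\kappa$ is therefore integral and ample, with $L^2=8$. It is not divisible by $2$, by \eqref{eq:noB}. No elliptic pencil has $L$-degree at most $2$, since none has area at most $1$. So $L$ is very ample by (K4).
\end{proof}

\section{Conics on octic K3 surfaces}\label{sec:octic}

In this section $X\subset\IP^5$ is a smooth octic K3 surface with hyperplane class $L$, and $\kappa=L/2$. A \emph{conic} is a smooth conic or a pair of distinct meeting lines. By (K1), the conics correspond bijectively to the roots of degree $2$. We denote their number by $N$.

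Distinct conics satisfy $0\le c\cdot c'\le2$. Indeed, $c-c'$ is orthogonal to $\kappa$ and is not a root, while $c\cdot c'\ge3$ would give $L=2(c+c')$. Let $\delta(c)$ now be the number of all conics $c'$ with $c\cdot c'=2$. Putting $E=c+c'$, we see that $\delta(c)$ is also the number of isotropic classes $E$ of degree $4$ with $c\cdot E=0$. Lemma~\ref{lem:key}(a) gives
\begin{equation}\label{eq:delta}
\sum_c\delta(c)\ge\tfrac3{76}N^2-3N .
\end{equation}
By (K3) and (K4), no isotropic class has degree $1$ or $2$.

\begin{pro}\label{pro:special}
If $X$ is not a complete intersection of three quadrics, then $N\le149$.
\end{pro}

\begin{proof}
There is an elliptic pencil $F$ of degree $3$. The isotropic classes of degree $4$ come in pairs $\{E,L-E\}$. Two distinct such classes satisfy $E\cdot E'\ge2$, since $E-E'$ is not a root. If they lie in different pairs, then also $E\cdot(L-E')\ge2$, so $\langle\bar E,\bar E'\rangle=0$. Now
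\[
\langle\bar E,\bar E\rangle=2,\qquad\langle\bar F,\bar F\rangle=\tfrac98,\qquad|\langle\bar E,\bar F\rangle|=|\tfrac32-E\cdot F|\ge\tfrac12 .
\]
By Bessel's inequality there are at most $9$ pairs. We claim that each $E$ is orthogonal to at most $24$ conics. Then $\sum\delta(c)\le432$, and \eqref{eq:delta} gives $N\le149$.

Suppose that $E$ is nef. It is then an elliptic pencil, and the conics orthogonal to $E$ lie in its fibres. The fibres have degree $4$, so the reducible ones have type $\mathrm I_2$, $\mathrm I_3$, $\mathrm I_4$, $\mathrm{III}$ or $\mathrm{IV}$. These contain at most $2$, $2$, $4$, $2$, $2$ conics respectively, which never exceeds their Euler number.

Suppose that $E$ is not nef. By (K3), $E=F'+l$, where $F'$ is an elliptic pencil of degree $3$ and $l$ is a line with $l\cdot F'=1$. The conics orthogonal to $E$ come in pairs with sum $E$. As $E\cdot F'=1$, one member $c$ of each pair has $c\cdot F'=0$, and so $c\cdot l=0$. Thus $c$ lies in a fibre of $F'$, and it is residual to the unique component of that fibre which meets $l$. There are at most $12$ reducible fibres, hence at most $12$ pairs.
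\end{proof}

\subsection{The net of quadrics}
For the rest of this section $X$ is a complete intersection of three quadrics. Let $\NN\cong\IP^2$ be the net of quadrics containing $X$, and let $\Delta\subset\NN$ be defined by the determinant. For a line $\ell\subset\NN$, let $B_\ell\subset\IP^5$ be the base locus of this pencil. Since $X$ is smooth,
\begin{equation}\label{eq:smooth}
\text{\it the vertex of a singular quadric in $\NN$ does not meet $X$.}
\end{equation}
On the vertex of such a quadric, $X$ is cut out by two equations. So every member of $\NN$ has rank at least $4$. Likewise $X$ is cut out on $B_\ell$ by one equation, so
\begin{equation}\label{eq:finite}
\text{\it only finitely many points of $B_\ell$ lie on the vertex of a member of $\ell$.}
\end{equation}

\begin{lemma}\label{lem:net}
\begin{enumerate}
\item[(a)] The curve $\Delta$ is a reduced sextic. Its singular points are the quadrics of rank $4$, and they correspond bijectively to the pairs $\{E,L-E\}$ of isotropic classes of degree $4$. These classes are elliptic pencils.
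\item[(b)] The plane of a conic $c$ lies in $B_\ell$ for a unique line $\ell=\ell(c)$. Conversely, every plane contained in some $B_\ell$ meets $X$ in a conic.
\item[(c)] A conic $c$ lies in a fibre of $E$ or of $L-E$ if and only if $\ell(c)$ passes through the corresponding singular point of $\Delta$. In particular $\delta(c)$ is the number of singular points of $\Delta$ on $\ell(c)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) At a quadric of rank $5$ with vertex $x$, the differential of the determinant is proportional to $q\mapsto q(x)$, which is non-zero by \eqref{eq:smooth}. At a quadric of rank $4$ the determinant vanishes to order at least $2$.

A quadric $Q$ of rank $4$ is a cone over $\IP^1\times\IP^1$ with vertex disjoint from $X$. Its two families of $3$-spaces cut out two pencils $E$ and $L-E$ of quartic curves on $X$, and $Q$ is the union of the spans of the members of either pencil. Conversely, let $E$ be isotropic of degree $4$. No isotropic class has degree $1$, $2$ or $3$, so $E$ and $L-E$ are elliptic pencils by (K3). If $(s_0,s_1)$ and $(s'_0,s'_1)$ are bases of their sections, the linear forms $x_{ij}=s_is'_j$ satisfy $x_{00}x_{11}=x_{01}x_{10}$. This is a non-zero quadric in $\NN$ of rank at most $4$, hence of rank $4$, and it gives back the pair. There are finitely many isotropic classes of degree $4$, so $\Delta$ is a reduced curve.

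(b) On the plane $\Pi$ of $c$, the members of $\NN$ restrict to multiples of the equation of $c$, and not all to zero. So exactly a pencil of them contains $\Pi$. Conversely, if $\Pi\subset B_\ell$, then $\Pi\cap X$ is a plane curve of degree $2$. It is a divisor on $X$ of arithmetic genus $0$, hence a root of degree $2$.

(c) The conic $c$ lies in a fibre of $E$ or of $L-E$ if and only if $\Pi$ lies in one of the $3$-spaces of $Q$. Every plane contained in $Q$ lies in such a $3$-space. Finally, $c\cdot E$ and $c\cdot(L-E)$ do not both vanish.
\end{proof}

We call a line $\ell\not\subset\Delta$ a \emph{tritangent} if all its intersection multiplicities with $\Delta$ are even. It then contains at most three singular points of $\Delta$. Let $t_k$ be the number of tritangents containing exactly $k$ singular points, and let $j$ be the number of lines contained in $\Delta$.

\begin{pro}\label{pro:formula}
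\begin{enumerate}
\item[(a)] A line $\ell\subset\Delta$ meets the rest of $\Delta$ transversally in five distinct points. Its base locus $B_\ell$ is a cone whose vertex is a point, and it contains exactly $16$ planes, all passing through the vertex.
\item[(b)] If $\ell\not\subset\Delta$, then $B_\ell$ contains a plane if and only if $\ell$ is a tritangent. In that case it contains exactly $2^k$ planes, where $k$ is the number of singular points of $\Delta$ on $\ell$.
\end{enumerate}
Consequently
\[
N=16j+t_0+2t_1+4t_2+8t_3 .
\]
\end{pro}

\begin{proof}
(a) A general $q\in\ell$ has rank $5$, with vertex $x_q$ say. The tangent line to $\Delta$ at $q$ consists of the quadrics through $x_q$, and it equals $\ell$. So $x_q\in B_\ell$. By \eqref{eq:finite}, $x_q=x$ does not depend on $q$. Thus $B_\ell$ is a cone with vertex $x$ over an intersection $S$ of two quadrics in $\IP^4$, and $S$ is smooth, again by \eqref{eq:finite}. So $S$ is a del Pezzo surface of degree $4$. It contains $16$ lines and no plane, and the discriminant $d_S$ of its pencil has five distinct roots. The planes of $B_\ell$ are the cones over the $16$ lines. If $q_0,q_1$ span $\ell$ and $q_2\in\NN\setminus\ell$, then $q_2(x)\ne0$ and
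\[
\det(aq_0+bq_1+zq_2)=z\,q_2(x)\,d_S(a,b)+O(z^2).
\]
This gives the transversality.

(b) Choose generators $q_0,q_1$ of $\ell$ with $q_0$ non-degenerate. Write $q_1(x,y)=q_0(Tx,y)$, with $T$ self-adjoint on $\IC^6$. The planes of $B_\ell$ are the $T$-invariant Lagrangian subspaces for $q_0$. The generalized eigenspaces of $T$ are mutually orthogonal, and their dimensions are the intersection multiplicities of $\ell$ with $\Delta$. An invariant Lagrangian is a direct sum of invariant Lagrangians of these eigenspaces, so it can exist only if $\ell$ is a tritangent.

Let $U$ be a generalized eigenspace of even dimension, with eigenvalue $\lambda$, and let $M=(T-\lambda)|_U$. It suffices to show that $U$ has one invariant Lagrangian if $\dim\ker M=1$, and two if $\dim\ker M=2$.

In the first case $M$ is a single Jordan block, so $U$ has one invariant subspace of each dimension. The one of half dimension equals its orthogonal complement.

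In the second case $q_0$ does not vanish on $\ker M$, by \eqref{eq:finite}. Choose $x\in\ker M$ with $q_0(x)\ne0$ and write $U=\IC x\perp U'$. Then $M|_{U'}$ is a single Jordan block, of size $2r+1$ say. Let $K\subset K'$ be its invariant subspaces of dimensions $r$ and $r+1$. They are orthogonal complements of each other in $U'$. An invariant Lagrangian of $U$ meets $U'$ in an invariant isotropic subspace of dimension at least $r$, which must be $K$. So it corresponds to an isotropic line in the non-degenerate plane $(\IC x\oplus K')/K$. There are two such lines, and both are invariant because $M$ acts by zero on this plane.

The formula follows from Lemma~\ref{lem:net}(b).
\end{proof}

By Lemma~\ref{lem:net}(c) and Proposition~\ref{pro:formula},
\[
\sum_c\delta(c)=3N+32j-R,\qquad\text{where } R=3t_0+4t_1+4t_2 .
\]
So \eqref{eq:delta} becomes
\begin{equation}\label{eq:jR}
\tfrac3{76}\,N(N-152)\le32j-R .
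\end{equation}
Note also that no three lines of $\Delta$ are concurrent, and that a tritangent meets each line of $\Delta$ at a singular point of $\Delta$.

\begin{pro}\label{pro:sixlines}
If $N>160$, then $\Delta$ is a union of six lines.
\end{pro}

\begin{proof}
The left-hand side of \eqref{eq:jR} exceeds $57$, so $j\ge2$. As $j\ne5$, there are three cases to exclude.

\medskip
\noindent{\bf Assume that $j=2$.} Then $t_0=0$, so $N$ is even and $N\ge162$. The left-hand side of \eqref{eq:jR} exceeds $63$, so $R=0$. Then $8$ divides $N$, so $N\ge168$, which contradicts \eqref{eq:jR}.

\medskip
\noindent{\bf Assume that $j=3$.} Then $t_0=t_1=0$, so $4$ divides $N$ and $N\ge164$. The left-hand side of \eqref{eq:jR} exceeds $77$, so $t_2\le4$. The curve $\Delta$ is the union of a triangle and an irreducible cubic $\Gamma$, which has at most one singular point.

A tritangent through no vertex of the triangle meets two given sides at points of $\Gamma$, so there are at most $9$ of these. A tritangent through a vertex meets the triangle in only two points. If it contains three singular points, it passes through the singular point of $\Gamma$, so there are at most $3$ of these. Hence $t_3\le12$ and $N\le48+16+96=160$.

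\medskip
\noindent{\bf Assume that $j=4$.} Then $\Delta=\ell_1\cup\dots\cup\ell_4\cup\Gamma$, where $\Gamma$ is a smooth conic containing none of the six vertices of the quadrilateral. A tritangent contains at most three singular points, so it passes through a vertex.

Consider two opposite vertices, say $p=\ell_1\cap\ell_2$ and $p'=\ell_3\cap\ell_4$. A tritangent through $p$, other than the diagonal $pp'$, joins a point of $\Gamma\cap\ell_3$ to a point of $\Gamma\cap\ell_4$. So there are at most two of these. If there are two, then the harmonic homology with centre $p$ which preserves $\Gamma$ exchanges $\ell_3$ and $\ell_4$. So $p'$ lies on its axis, the polar of $p$. As $p'\notin\Gamma$, the diagonal is then not tangent to $\Gamma$, and it is not a tritangent. The same applies with $p$ and $p'$ exchanged.

Therefore the tritangents through $p$ or $p'$ contribute at most $\max(4\cdot8,\ 2\cdot8+4)=32$ to $N$. There are three pairs of opposite vertices, so $N\le64+96=160$.
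\end{proof}

\section{Brandhorst--Hashimoto's example}\label{sec:BH}

Let $P_1,\dots,P_6$ be points of a plane, no three of them collinear. A partition $ij|kl|mn$ of $\{1,\dots,6\}$ into pairs is \emph{concurrent} if the lines $P_iP_j$, $P_kP_l$, $P_mP_n$ meet in a point, called a Brianchon point. We denote by $b$ the number of concurrent partitions.

\begin{lemma}\label{lem:diagonal}
Let $X$ be a smooth intersection of three quadrics for which $\Delta=\ell_1\cup\dots\cup\ell_6$. Regard the $\ell_i$ as points $P_i$ of the dual plane. Then $X$ is determined up to projective equivalence by the projective class of the set $\{P_1,\dots,P_6\}$, and $N=96+8b$.
\end{lemma}

\begin{proof}
Let $v_i\in\IC^6$ represent the vertex of $B_{\ell_i}$. For $i\ne k$ the pencils $\ell_i$ and $\ell_k$ span the net, so $q(v_i,v_k)=0$ for every $q$ in the net. The linear form $\lambda_i(q)=q(v_i)$ is non-zero by \eqref{eq:smooth}, and it defines $\ell_i$. For general $q$ the $v_i$ are thus orthogonal and non-isotropic, so they form a basis. In this basis $X$ is given by the equations $\sum\lambda_i(q)x_i^2=0$. Rescaling the $v_i$ rescales the $\lambda_i$, which proves the first assertion.

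The tritangents are the lines through three nodes which pair off the six lines. They correspond to the concurrent partitions, and Proposition~\ref{pro:formula} gives $N=96+8b$.
\end{proof}

\begin{lemma}\label{lem:hexagon}
We have $b\le6$ or $b=10$. Up to projective equivalence there is exactly one set of six points with $b=10$, namely the set of columns of the coefficient matrix of \eqref{eq:BH}.
\end{lemma}

\begin{proof}
Suppose that $b\ge7$. Since $3b>15$, some pair occurs in two concurrent partitions. We may label these $13|24|56$ and $14|23|56$, and choose coordinates with
\[
P_1=(1:0:0),\quad P_2=(0:1:0),\quad P_3=(0:0:1),\quad P_4=(1:1:1).
\]
Then $P_5P_6$ is the line $z=x+y$, and $12|34|56$ is not concurrent. We can write $P_5=(u:1:u+1)$ and $P_6=(v:1:v+1)$, with $uv\ne0$. Each of the other twelve partitions is concurrent precisely when a $3\times3$ determinant vanishes. The conditions are:
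\[
\begin{array}{l|l}
uv=1&12|35|46,\quad12|36|45,\quad34|15|26,\quad34|16|25\\
u-v=1&13|26|45,\quad24|16|35\\
v-u=1&13|25|46,\quad24|15|36\\
u-v=uv&23|15|46,\quad14|25|36\\
v-u=uv&23|16|45,\quad14|26|35
\end{array}
\]
If $uv\ne1$, at most two rows hold, and $b\le2+2+2$. If $uv=1$, then $b=10$ when $u-v=\pm1$, and $b=6$ otherwise.

So $b=10$, and after exchanging $P_5$ and $P_6$ we have $(u,v)=(\phi,1/\phi)$ or $(-1/\phi,-\phi)$. The map $(x:y:z)\mapsto(y-z:y:y-x)$ permutes $P_1,\dots,P_4$ and sends $(u:1:u+1)$ to $(-u:1:1-u)$. It therefore exchanges the two sets of six points. Finally, the map $(x:y:z)\mapsto(z/\phi:-y/\phi:x)$ sends the columns of \eqref{eq:BH} to the set with $(u,v)=(\phi,1/\phi)$.
\end{proof}

\begin{theorem}\label{thm:octic}
The surface $\XBH$ contains exactly $176$ conics, all smooth, and no lines. A smooth octic K3 surface which is not projectively equivalent to $\XBH$ contains at most $160$ conics.
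\end{theorem}

\begin{proof}
The surface $\XBH$ is smooth \cite[\S5]{BS}, and its discriminant is the union of the six lines given by the columns of \eqref{eq:BH}. By Lemmas~\ref{lem:diagonal} and~\ref{lem:hexagon} it has $96+80$ conics.

Let $\mathbf T$ be its transcendental lattice. By \cite[\S2]{BS}, the lattice $\IZ L\oplus\mathbf T$ has index $2$ in the $M_{20}$-invariant sublattice of $H^2(\XBH,\IZ)$. As $\mathbf T$ is primitive, $(L+w)/2$ is integral for some $w\in\mathbf T$. So every curve on $\XBH$ has even degree, and there are no lines (see also \cite[Theorem~1.1]{D4}).

Now let $X$ have more than $160$ conics. By Propositions~\ref{pro:special} and~\ref{pro:sixlines}, Lemma~\ref{lem:diagonal} applies to $X$ and gives $b\ge9$. By Lemma~\ref{lem:hexagon}, $X$ is projectively equivalent to $\XBH$.
\end{proof}

\begin{remark}
The bound $160$ is sharp. It is attained by an octic with an action of Mukai's group $T_{192}$ \cite[\S1.1]{D4}.
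\end{remark}

\section{Final Remarks}

To finish the proof of the Main Theorem we must count lines and smooth conics together.

\begin{pro}\label{pro:lines}
Let $X$ be a smooth octic K3 surface with $n_1$ lines and $n_2$ smooth conics. If $X$ is not projectively equivalent to $\XBH$, then $n_1+n_2\le175$.
\end{pro}

\begin{proof}
Suppose that $n_1+n_2\ge176$. By Theorem~\ref{thm:octic} we have $n_2\le160$, so $n_1\ge16$. There are $N-n_2$ pairs of meeting lines. Removing one line from each pair leaves a set of disjoint lines, and there are at most $19$ of these, as they span a negative definite lattice. Hence $N\ge n_1+n_2-19\ge157$. By Proposition~\ref{pro:special} and \eqref{eq:jR}, $X$ is an intersection of three quadrics and $\Delta$ contains a line $\ell$.

Let $\{E_i,L-E_i\}$, for $1\le i\le5$, be the pairs of pencils given by the five singular points on $\ell$. Let $n_0$ be the number of smooth conics among the $16$ conics with $\ell(c)=\ell$. For each $i$, the singular fibres of $E_i$ and $L-E_i$ have at most $48$ components in total. These components include the $n_0$ conics, by Lemma~\ref{lem:net}(c). They also include every line $l$ of $X$, since $l\cdot E_i+l\cdot(L-E_i)=1$. For any other smooth conic $c$, the line $\ell(c)$ meets $\ell$ at one of the five singular points, so $c$ is such a component for some $i$. Therefore $n_2\le n_0+5(48-n_1-n_0)$, that is,
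\[
176\le n_1+n_2\le240-4(n_1+n_0).
\]
It follows that $n_1=16$ and $n_0=0$, so the $16$ conics are all reducible. No two of them share a line, because their planes pass through the vertex of $B_\ell$, which is not on $X$. So $n_1\ge32$, a contradiction.
\end{proof}

\begin{theorem}\label{thm:main}
A K3 surface $X$ with a K\"ahler class $\kappa$ of volume $1$ contains at most $176$ rational curves of area at most $1$. Equality holds if and only if $(X,2\kappa)\cong(\XBH,L)$.
\end{theorem}

\begin{proof}
Suppose that there are at least $176$ such curves. By Theorem~\ref{thm:reduction}, $2\kappa$ embeds $X$ as a smooth octic, and the curves in question are its lines and smooth conics. By Proposition~\ref{pro:lines} this octic is $\XBH$, which has exactly $176$ of them by Theorem~\ref{thm:octic}.
\end{proof}

\begin{cor}\label{cor:degree}
Let $h$ be an ample class on a K3 surface $X$, and let $d\ge1$ be an integer with $h^2\ge2d^2$. Then $X$ contains at most $176$ rational curves of degree at most $d$. Equality holds if and only if $d$ is even and $(X,h)\cong(\XBH,\frac d2L)$.
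\end{cor}

\begin{proof}
Apply Theorem~\ref{thm:main} to $\kappa=\sqrt{2/h^2}\,h$. In the case of equality the $176$ curves have area exactly $1$, so $h^2=2d^2$ and $h=d\kappa=\frac d2L$. Then $d$ is even, because $L$ is primitive.
\end{proof}

\begin{remark}
Lemma~\ref{lem:key}(b) also gives a bound that involves no polarization. If $N$ smooth rational curves on a complex K3 surface have pairwise intersection numbers at most $1$, then $\Phi=0$. With Remark~\ref{rem:span}, this gives $N\le96$.
\end{remark}

\begin{remark}
In volume $1$, the conics of a sextic have area $2/\sqrt3$ and those of a quartic have area $\sqrt2$. It is natural to ask whether the bounds $285$ and $800$ of \cite{D3,D5} hold for all K\"ahler classes at these two thresholds. Our argument does not decide this, since beyond area $1$ the elliptic pencils no longer give an obtuse set.
\end{remark}

\begin{thebibliography}{99}

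\bibitem{BS} C.~Bonnaf\'e and A.~Sarti, \emph{K3 surfaces with maximal finite automorphism groups containing $M_{20}$}, Ann. Inst. Fourier \textbf{71} (2021), 711--730.

\bibitem{BH} S.~Brandhorst and K.~Hashimoto, \emph{Extensions of maximal symplectic actions on K3 surfaces}, Ann. H. Lebesgue \textbf{4} (2021), 785--809.

\bibitem{D1} A.~Degtyarev, \emph{Lines on smooth polarized K3-surfaces}, Discrete Comput. Geom. \textbf{62} (2019), 601--648.

\bibitem{D2} A.~Degtyarev, \emph{Tritangents to smooth sextic curves}, Ann. Inst. Fourier \textbf{72} (2022), 2299--2338.

\bibitem{D3} A.~Degtyarev, \emph{Conics in sextic K3-surfaces in $\IP^4$}, arXiv:2010.07412.

\bibitem{D4} A.~Degtyarev, \emph{Conics on Barth--Bauer octics}, arXiv:2210.06966.

\bibitem{D5} A.~Degtyarev, \emph{Conics on smooth quartic surfaces}, arXiv:2407.00493.

\bibitem{DR1} A.~Degtyarev and S.~Rams, \emph{Periodic sharpness of Miyaoka's bound for smooth rational curves}, arXiv:2512.06145.

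\bibitem{DR2} A.~Degtyarev and S.~Rams, \emph{On large configurations of lines on quartic surfaces}, arXiv:2506.22733.

\bibitem{DGS} P.~Delsarte, J.-M.~Goethals and J.~J.~Seidel, \emph{Spherical codes and designs}, Geom. Dedicata \textbf{6} (1977), 363--388.

\bibitem{Dy} R.~H.~Dye, \emph{Hexagons, conics, $A_5$ and $\mathrm{PSL}_2(K)$}, J. London Math. Soc. (2) \textbf{44} (1991), 270--286.

\bibitem{Hu} D.~Huybrechts, \emph{Lectures on K3 surfaces}, Cambridge University Press, 2016.

\bibitem{IK} C.~Ingalls and M.~Khalid, \emph{Rank two sheaves on K3 surfaces: a special construction}, arXiv:0803.0179.

\bibitem{Mi} Y.~Miyaoka, \emph{Counting lines and conics on a surface}, Publ. Res. Inst. Math. Sci. \textbf{45} (2009), 919--923.

\bibitem{Mu} S.~Mukai, \emph{Finite groups of automorphisms of K3 surfaces and the Mathieu group}, Invent. Math. \textbf{94} (1988), 183--221.

\bibitem{RS1} S.~Rams and M.~Sch\"utt, \emph{64 lines on smooth quartic surfaces}, Math. Ann. \textbf{362} (2015), 679--698.

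\bibitem{RS2} S.~Rams and M.~Sch\"utt, \emph{24 rational curves on K3 surfaces}, Commun. Contemp. Math. \textbf{25} (2023), Paper No.~2250008.

\bibitem{SD} B.~Saint-Donat, \emph{Projective models of K-3 surfaces}, Amer. J. Math. \textbf{96} (1974), 602--639.

\bibitem{Se} B.~Segre, \emph{The maximum number of lines lying on a quartic surface}, Quart. J. Math. Oxford Ser. \textbf{14} (1943), 86--96.

\end{thebibliography}

\end{document}
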